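\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calS}{\mathcal S}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ket}[1]{\lvert #1\rangle}

\begin{document}
\title{On the anyons of sign-free quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
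\maketitle

\begin{abstract}
We determine the anyon theories of gapped two-dimensional spin systems with a stoquastic Hamiltonian, that is, one whose off-diagonal matrix elements in a product basis are non-positive. A unitary modular tensor category of central charge zero modulo $8$ is realized by such a system if and only if it is the representation category of the untwisted quantum double of a finite group. In particular, every Levin--Wen phase whose anyons are not those of one of Kitaev's quantum double models has an intrinsic sign problem. For any central charge, the product of a sign-free anyon theory with its mirror image is an untwisted double, so its braiding is never universal. The Hamiltonians need not be commuting, frustration-free or translation invariant, but they have to be given on square lattices with isolated branch points. The proof shows that the ground state spaces form a topological field theory with non-negative matrix elements, and then classifies such theories.
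\end{abstract}

\section{Introduction}
The anyons of a gapped two-dimensional spin system are described by a braided tensor category, which should depend only on the phase. Cha, Naaijkens and Nachtergaele~\cite{CNN} proved this for almost localized charges and applied it to Kitaev's abelian quantum double models~\cite{Kitaev}. Ogata~\cite{Ogata} derived the invariant from approximate Haag duality, and Bols and Kj{\ae}r~\cite{BolsKjaer} computed it for the Levin--Wen models~\cite{LevinWen}. Once the invariant exists, one wants to know how properties of the Hamiltonian constrain it. Several questions of this kind close~\cite{CNN}.

We answer such a question for \emph{stoquastic} Hamiltonians, those whose off-diagonal matrix elements in a product basis are real and non-positive. This is the standard condition under which quantum Monte Carlo methods have no sign problem. The quantum double models are stoquastic, and most other exactly solvable models of topological order are not. That alone proves little, since one may change the basis, add spins, or move to another Hamiltonian in the same phase. A phase has an \emph{intrinsic} sign problem if none of this helps. Which phases have one?

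Hastings~\cite{Hastings} raised this question and proved an obstruction for commuting Hamiltonians in the double semion phase. The later results that we know of are physical arguments based on the torus. Ringel and Kovrizhin~\cite{RK} treated chiral phases. Smith, Golan and Ringel~\cite{SGR} observed that the ground space on a torus has a non-negative basis which a Dehn twist must permute, and concluded that the topological spins form complete sets of roots of unity; see also~\cite{GSR}. Seo, You, Kim and Cho~\cite{Seo} obtained positivity of higher Gauss sums. All of these are necessary conditions on the modular data. We are not aware of an earlier necessary and sufficient condition.

Our main result is that, at central charge zero, the quantum double models exhaust the possibilities. Thus the doubled Fibonacci and doubled Ising phases have an intrinsic sign problem, and so does every twisted quantum double that is not equivalent to an untwisted one. We ask that the Hamiltonian be defined, and remain gapped, on lattices with isolated branch points. This is a weak form of the usual requirement that a topological phase can be placed on any surface.

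We now outline the argument. Handles can be created and manipulated by moving branch points, as in the work of Barkeshli, Jian and Qi on genons~\cite{BJQ}. We show that each such move is implemented on the ground space by a single matrix unit together with imaginary time evolution. Both are non-negative. Hence \emph{every} cobordism acts by a non-negative matrix, which extends the observation of~\cite{SGR} from Dehn twists of the torus to the whole field theory. Next, a non-negative matrix that is entrywise dominated by the identity is diagonal. This singles out a class of anyons whose Wilson lines are diagonal. They form a maximal symmetric subcategory, which supplies a finite group $G$, and positivity forces the invariant of a three-manifold to count its flat $G$-connections. Finally, three-manifold invariants determine the category.

Section~\ref{sec:main} contains the assumptions and the results. Section~\ref{sec:pos} constructs the non-negative field theory and Section~\ref{sec:tqft} classifies it. In Section~\ref{sec:LW} we show that the assumptions are stable along gapped paths and hold in all Levin--Wen phases. The appendices treat the spectral flow and the reconstruction of a category from its invariants.

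\section{Assumptions and main results}\label{sec:main}
Let $\calC$ be a unitary modular tensor category, with simple objects $a$, dimensions $d_a$ and twists $\theta_a$, and put $\calD^2=\sum_a d_a^2$. We write $V$ for its Reshetikhin--Turaev field theory~\cite{Turaev}. It assigns a Hilbert space $V(\Sigma)$ to each closed oriented surface and a linear map to each cobordism, with $V(S^3)=\calD^{-1}$. We say that $\calC$ has \emph{central charge zero} (modulo $8$) if $\sum_a d_a^2\theta_a=\calD$. In that case $V$ is a functor, and in general it is one up to phases. Every Drinfeld center $\calZ(\calF)$ has central charge zero. This includes $\Rep D(G)=\calZ(\mathrm{Vec}_G)$, the anyon theory of the quantum double model of a finite group $G$.

\subsection{Lattices and Hamiltonians}
Let $S_L$ be the surface of the cube $[0,L]^3$, divided into unit squares, and let $B_r(x)$ denote its balls in the graph distance. A \emph{lattice} $\Gamma$ is a finite covering of the graph of $S_L$ whose monodromy around each square is trivial or a transposition. Squares of the second kind are \emph{branch faces}. Above each of them two squares have merged into an octagon. Filling in the faces gives a closed oriented surface $\Sigma_\Gamma$, possibly disconnected. The \emph{separation} of $\Gamma$ is the least distance between two branch faces, and $\Gamma$ is \emph{admissible} if this is at least $L^{1/4}$.

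The numbers of sheets and of branch faces always stay bounded as $L\to\infty$. The constants $C,c>0$ may depend on these bounds and may change from line to line, and $L$ is always assumed large. We write
\[
\eta(u)=L^{C}e^{-cu^{3/4}},
\]
and $O(L^{-\infty})$ for quantities that decay faster than any power of $L$.

Each vertex of $\Gamma$ carries a copy of $\CC^d$, and $\calH_\Gamma$ is their tensor product. After numbering the sheets above each vertex, all lattices with the same $L$ and the same number of sheets have the same Hilbert space. An operator is \emph{supported in} $B_r(x)$ if it acts only on the sites above this ball.

A \emph{Hamiltonian family} assigns to each admissible lattice an operator $H_\Gamma=\sum_{v\in\Gamma}h_{\Gamma,v}$. The terms are self-adjoint and uniformly bounded. The term $h_{\Gamma,v}$ acts on the ball of a fixed radius $R$ around $v$ in $\Gamma$, and depends only on $L$ and on that ball together with its projection to $S_L$. In particular, an isomorphism of coverings induces a permutation of tensor factors that intertwines the Hamiltonians. The family is \emph{stoquastic} if the off-diagonal entries of every $H_\Gamma$ in the product basis are real and non-positive. Then $e^{-tH_\Gamma}$ has non-negative entries for all $t\geq0$.

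\subsection{Realizations of an anyon theory}
A \emph{modification} consists of admissible lattices $\Gamma,\Gamma'$ that coincide outside a ball $B_r(x)$, and a \emph{width} $w$ with $2r\le w\le L/4$, such that one of the following holds.
\begin{itemize}
\item[(M0)] $\Gamma'=\Gamma$, and $B_w(x)$ meets at most one branch face.
\item[(M1)] $B_w(x)$ meets exactly one branch face of $\Gamma$, and $\Gamma'$ is obtained by moving it to a neighbouring square within $B_r(x)$.
\item[(M2)] $B_w(x)$ meets no branch face of $\Gamma$, and $\Gamma'$ is obtained by cutting two sheets along a slit in $B_r(x)$ and regluing them crosswise. This creates two branch faces.
\end{itemize}
Each modification has an isometry $T:V(\Sigma_\Gamma)\to V(\Sigma_{\Gamma'})$. In the first two cases it is induced by the homeomorphism that is the identity outside the affected disks. In the third case $\Sigma_{\Gamma'}$ arises from $\Sigma_\Gamma$ by attaching a $1$-handle, and $T$ is the map of this cobordism, rescaled to an isometry.

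\begin{defn}\label{def:real}
A Hamiltonian family \emph{realizes} $\calC$ if there are $\gamma>0$ and isometries $J_\Gamma:V(\Sigma_\Gamma)\to\calH_\Gamma$ with the following properties.
\begin{itemize}
\item[(R0)] The range of $J_\Gamma$ is the spectral subspace of the lowest $\dim V(\Sigma_\Gamma)$ eigenvalues of $H_\Gamma$, and the rest of the spectrum lies at least $\gamma$ above these. Up to phases, the $J_\Gamma$ commute with isomorphisms of coverings and are multiplicative under disjoint unions.
\item[(R1)] For each modification and $0\le u\le w$ there is a contraction $O$ supported in $B_{r+u}(x)$ with $\|OJ_\Gamma-J_{\Gamma'}T\|\le\eta(u)$.
\item[(R2)] For each modification and each $O$ supported in $B_{w-u}(x)$, the operator $J_{\Gamma'}^*OJ_\Gamma$ is within $\eta(u)\|O\|$ of a multiple of $T$.
\end{itemize}
\end{defn}

For (M0), condition (R2) is the local indistinguishability of ground states. The remaining cases say that a local change of the lattice can be carried out by a local operator, and in essentially one way only.

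\subsection{Stability and the main theorem}
Two families are \emph{in the same phase} if they are joined by a path of families that keeps the gap in (R0) open uniformly. The terms along the path must be piecewise $C^1$ with uniformly bounded derivatives. One may also add spins with the on-site Hamiltonian $1-\lvert0\rangle\langle0\rvert$. The first result is the counterpart, in the present setting, of the stability theorem of~\cite{CNN}.

\begin{thm}\label{thm:stab}
If a family realizes $\calC$, so does every family in the same phase. The Levin--Wen model of a unitary fusion category $\calF$ realizes $\calZ(\calF)$.
\end{thm}

\begin{thm}\label{thm:main}
Suppose that a stoquastic family realizes $\calC$. Then there is a finite group $G$ for which there are the following braided tensor equivalences.
\begin{enumerate}
\item $\calC\boxtimes\calC^{\rm rev}\simeq\Rep D(G\times G)$.
\item If $\calC$ has central charge zero, $\calC\simeq\Rep D(G)$.
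\end{enumerate}
Conversely, $\Rep D(G)$ is realized by a stoquastic family for every finite group $G$.
\end{thm}

\begin{cor}\label{cor:LW}
If the phase of the Levin--Wen model of $\calF$ contains a stoquastic family, then $\calZ(\calF)\simeq\Rep D(G)$ for a finite group $G$.
\end{cor}

\begin{cor}\label{cor:univ}
If a stoquastic family realizes $\calC$, then all $d_a$ are integers and all braid group representations of $\calC$ have finite image.
\end{cor}

Corollary~\ref{cor:LW} combines the two theorems. Corollary~\ref{cor:univ} follows from part 1, since both properties hold for quantum doubles of finite groups~\cite{ERW}. By~\cite{Ogata,BolsKjaer}, the category $\calZ(\calF)$ in Corollary~\ref{cor:LW} is also that of the finite superselection sectors of the phase on the infinite plane.

\section{Non-negative structure of the ground spaces}\label{sec:pos}
In this section a stoquastic family realizing $\calC$ is fixed. We put $P_\Gamma=J_\Gamma J_\Gamma^*$. For a modification we write $H,J,P$ and $H',J',P'$ for the operators belonging to $\Gamma$ and $\Gamma'$.

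\subsection{Local modifications}
For an operator $A$ between lattice Hilbert spaces, let $\nu(A)$ be the infimum of $\|e^{i\theta}A-N\|$ over real $\theta$ and matrices $N$ with non-negative entries. For contractions $A,B$,
\begin{equation}\label{eq:nu}
1+\nu(AB)\le(1+\nu(A))(1+\nu(B)).
\end{equation}

\begin{lemma}\label{lem:split}
Let $\Gamma$ be admissible with separation at least $w$, where $cL^{1/4}\le w\le L/4$, and let $E$ be the lowest eigenvalue of $H$. Then $\|(H-E)P\|\le\eta(w)$ and
\begin{equation}\label{eq:heat}
\|e^{-t(H-E)}-P\|\le\eta(w)+e^{-\gamma t},\qquad 0\le t\le L .
\end{equation}
\end{lemma}
\begin{proof}
A ball of radius $w/3$ meets at most one branch face. By (R2) for (M0), each $J^*h_{\Gamma,v}J$ is within $\eta(w)$ of a scalar. There are $O(L^2)$ terms, so the same is true of $J^*HJ$. This gives the first claim, and the second follows from the gap.
\end{proof}

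\begin{lemma}\label{lem:move}
Consider a modification of type {\rm(M1)} or {\rm(M2)} with $w\ge cL^{1/4}$ and $r\le Cw^{1/4}$, in which $\Gamma$ has separation at least $w$. Then $\nu(J'TJ^*)=O(L^{-\infty})$.
\end{lemma}
\begin{proof}
We first show that there is a real number $E'$ with
\begin{equation}\label{eq:eig}
\|(H'-E')J'T\|\le\eta(w).
\end{equation}
Let $h$ be a term of $H'$ at a vertex above $y\in S_L$. Suppose that $y\in B_{w/2}(x)$, and take $O$ from (R1) with $u=w/4$. Then $J'^*hJ'T$ is within $\eta(w)$ of $J'^*hOJ$. As $hO$ is supported in $B_{3w/4}(x)$, this is within $\eta(w)$ of a multiple of $T$ by (R2). If instead $y\notin B_{w/2}(x)$, the ball $B_{w/4}(y)$ misses $B_r(x)$ and so meets at most one branch face of $\Gamma'$. Then $J'^*hJ'$ is within $\eta(w)$ of a scalar. Summing over the terms gives \eqref{eq:eig}, because $H'$ preserves the range of $J'$.

Next take $O$ from (R1) with $u=w^{1/4}$, so that $\|J'^*OJ\|\ge1/2$. The support of $O$ has at most $C\sqrt w$ sites. Hence $O$ is a combination of at most $e^{C\sqrt w}$ matrix units, with coefficients of modulus at most one. One of these, $m$, satisfies $\|J'^*mJ\|\ge e^{-C\sqrt w}$. By (R2) there is $\lambda\in\CC$ with
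\begin{equation}\label{eq:unit}
\|P'mP-\lambda J'TJ^*\|\le\eta(w),\qquad|\lambda|\ge e^{-C\sqrt w}.
\end{equation}

Put $t=w^{3/5}$ and $N=e^{-t(H'-E')}\,m\,e^{-t(H-E)}$. This matrix has non-negative entries. By \eqref{eq:eig}, $E'$ is within $\eta(w)$ of one of the low eigenvalues of $H'$. By Lemma~\ref{lem:split}, these lie in an interval of length $O(L^{-\infty})$. Therefore
\[
\|e^{-t(H'-E')}\|\le2,\qquad\|e^{-t(H'-E')}(1-P')\|\le e^{-\gamma t/2}.
\]
Using \eqref{eq:heat}, then \eqref{eq:unit}, and then \eqref{eq:eig}, we obtain
\[
\|N-\lambda J'TJ^*\|\le\eta(w)+Ce^{-\gamma t/2}.
\]
After division by $|\lambda|$ the right-hand side is at most $L^Ce^{C\sqrt w-cw^{3/5}}=O(L^{-\infty})$.
\end{proof}

\subsection{Bases and cobordisms}
From now on a \emph{basis} is an orthonormal basis, given up to a common phase. A linear map between spaces with bases is \emph{non-negative} if its matrix has non-negative entries after multiplication by a phase. A non-negative unitary is a permutation matrix times a phase.

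\begin{defn}
The theory $V$ is \emph{non-negative} if the spaces $V(\Sigma)$ have bases such that disjoint unions carry the product basis and all cobordisms, including mapping cylinders, give non-negative maps.
\end{defn}

We use two classical facts about connected simple branched coverings of the sphere; see~\cite{BE} for both.
\begin{itemize}
\item[(B1)] (L\"uroth, Clebsch, Hurwitz.) Two such coverings of the same degree and genus can be deformed into each other by moving the branch points.
\item[(B2)] (Hilden.) In degree three, every orientation-preserving homeomorphism of the covering surface is isotopic to the lift of a homeomorphism of the sphere.
\end{itemize}

\begin{prop}\label{prop:nonneg}
If a stoquastic family realizes $\calC$, then $V$ is non-negative.
\end{prop}
\begin{proof}
Let $\beta$ be a simple branched covering of the surface of the unit cube, with total space $\Sigma_\beta$. Scaling by $L$ gives lattices $\Gamma_L(\beta)$ of separation at least $cL$. Fix a free ultrafilter on the values of $L$, and let $\mathcal K_\beta$ be the ultraproduct of the spaces $\calH_{\Gamma_L(\beta)}$. Real parts, absolute values and the coordinatewise order pass to $\mathcal K_\beta$. The isometries $J_{\Gamma_L(\beta)}$ define an isometry $J:V(\Sigma_\beta)\to\mathcal K_\beta$.

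By \eqref{eq:heat} with $t=L$, the projection $P=JJ^*$ preserves positivity. If $\xi$ is a real vector in its range, then $|\xi|=|P\xi|\le P|\xi|$. Since $P$ is a contraction, $P|\xi|=|\xi|$. So the range of $P$ is the complexification of a finite-dimensional vector sublattice. It therefore has an orthonormal basis of disjoint positive vectors, and this basis generates its positive cone. We pull it back to $V(\Sigma_\beta)$. A product of two such bases is again positive and orthonormal, so a disjoint union receives the product basis.

If a fixed map $T$ satisfies $\nu(J'TJ^*)\to0$ as $L\to\infty$, a phase multiple of $T$ preserves the positive cones, and $T$ is non-negative. We apply this in three cases.
\begin{itemize}
\item An isomorphism of coverings acts by a permutation of tensor factors.
\item A motion of the branch points is a sequence of $O(L)$ modifications (M1), for which we take $w=L^{1/4}/2$. By Lemma~\ref{lem:move} and \eqref{eq:nu}, the induced homeomorphism acts non-negatively.
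\item To add a slit between two sheets, first create one of length about $L^{1/4}$. This is a modification (M2) of width $cL$, to which Lemma~\ref{lem:move} applies. Then lengthen the slit by $O(L)$ modifications (M1). So the $1$-handle map is non-negative.
\end{itemize}

Adding a new sheet and joining it to the old surface by a slit raises the degree by one, and the resulting map is that of a homeomorphism. Together with (B1), this shows that any two connected coverings of the same genus are related by \emph{some} homeomorphism that matches their bases. Every orientation-preserving homeomorphism of the sphere is isotopic to the identity. So by (B2), \emph{every} orientation-preserving homeomorphism of a covering of degree three preserves its basis. Hence the bases can be transported to all closed oriented surfaces, consistently with all such homeomorphisms.

Any attachment of a $1$-handle is homeomorphic to the addition of a slit, and so is non-negative. The map of a $2$-handle is the adjoint of such a map. The $0$-handles and $3$-handles give maps between $\CC$ and the one-dimensional space $V(S^2)$. Every cobordism is a composition of handles and homeomorphisms.
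\end{proof}

\section{Non-negative field theories}\label{sec:tqft}
Throughout this section $V$ is non-negative, and inequalities between vectors or matrices are meant entrywise.

\subsection{Diagonal anyons}
Let $Y$ be a handlebody of genus $g$. The space $V(\partial Y)$ is spanned by the vectors of $\calC$-coloured ribbon networks in $Y$. Recording the colours that pass through a system of meridians $\mu_1,\dots,\mu_g$ gives the orthogonal decomposition
\begin{equation}\label{eq:handlebody}
V(\partial Y)=\bigoplus_{a_1,\dots,a_g}\Hom(1,a_1\otimes\bar a_1\otimes\dots\otimes a_g\otimes\bar a_g).
\end{equation}
The empty network gives the vector $V(Y)$, with $\|V(Y)\|^2=\calD^{g-1}$. Let $v_Y$ be its normalization. Since $Y$ is a cobordism, we can fix the phase of the basis so that $v_Y\ge0$. Let $\supp v_Y$ be the set of basis vectors that occur in $v_Y$, and let $\calB(Y)$ be their span.

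If $Y$ is embedded in the interior of $\Sigma\times[0,1]$, inserting networks defines a linear map $W:V(\partial Y)\to\operatorname{End}V(\Sigma)$ with $W(V(Y))=1$.

\begin{lemma}\label{lem:diag}
If $\xi\ge0$ then $W(\xi)\ge0$. If $\xi\in\calB(Y)$ then $W(\xi)$ is diagonal.
\end{lemma}
\begin{proof}
The map $W$ is given by the cobordism obtained by removing $Y$ from $\Sigma\times[0,1]$. It is therefore non-negative up to a phase, and $W(V(Y))=1$ shows that the phase is trivial. If $b\in\supp v_Y$, then $0\le\epsilon b\le V(Y)$ for some $\epsilon>0$. So $0\le\epsilon W(b)\le1$, and the off-diagonal entries of $W(b)$ vanish.
\end{proof}

Fix a solid torus $Y_1$ with meridian $\mu$ and longitude $\lambda$. Let $\ket a$ be the vector of its core coloured by $a$, so that $v:=v_{Y_1}=\ket1$. For a simple closed curve $\kappa$ on any surface, write $W_\kappa$ for the map $W$ given by a copy of $Y_1$ around $\kappa$. For a fusion subcategory $\calE$, let $\calE'$ be its centralizer and put
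\[
\Omega_\calE=\frac1{\dim\calE}\sum_{a\in\calE}d_a\ket a,\qquad\dim\calE=\sum_{a\in\calE}d_a^2 .
\]
We recall from~\cite{Mueger} that $a$ and $b$ centralize each other if and only if $S_{ab}/S_{11}=d_ad_b$, and that $\dim\calE\cdot\dim\calE'=\calD^2$. Moreover, $W_\kappa(\Omega_\calE)$ is the orthogonal projection onto the states whose colour through $\kappa$ lies in $\calE'$. In particular $W_\kappa(\Omega_\calC)$ projects onto the trivial colour.

\begin{lemma}\label{lem:E}
There is a fusion subcategory $\calE$ with $\calE'=\calE$ such that $\calB(Y_1)$ is spanned by the $\ket a$ with $a\in\calE$. Furthermore
\begin{equation}\label{eq:dom}
\Omega_\calC\ge\calD^{-1}\Omega_\calE\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
For $\xi\ge0$, the matrix $W_\mu(\xi)$ on $V(\partial Y_1)$ is non-negative and maps $v$ to a multiple of $v$. It therefore preserves $\calB(Y_1)$. We have $W_\mu(\ket b)\ket a=(S_{ba}/S_{1a})\ket a$, and $S$ is invertible. So these matrices span all operators that have the $\ket a$ as eigenvectors. It follows that $\calB(Y_1)$ is spanned by the $\ket a$ for $a$ in some set $\calE$ containing $1$.

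For $a\in\calE$, the operator $W_\lambda(\ket a)$ is diagonal by Lemma~\ref{lem:diag}, so it preserves $\calB(Y_1)$. It acts as fusion with $a$. Thus $\calE$ is closed under fusion and, being finite, defines a fusion subcategory. For $a,b\in\calE$, the diagonal operators $W_\lambda(\ket a)$ and $W_\mu(\ket b)$ commute. Applying both products to $v$ gives $S_{ba}/S_{1a}=d_b$. Hence $\calE\subset\calE'$.

The vector $\calD\,\Omega_\calC$ is, up to a phase, that of the solid torus with meridian $\lambda$. So it is non-negative up to a phase, and $\langle v,\Omega_\calC\rangle>0$ shows that $\Omega_\calC\ge0$. Its orthogonal projection onto $\calB(Y_1)$ is $\calD^{-2}\dim\calE\cdot\Omega_\calE$. This projection only deletes coordinates, so
\[
\Omega_\calC\ge\calD^{-2}\dim\calE\cdot\Omega_\calE\ge0 .
\]
Apply $W_\mu$. On the left we get $\lvert v\rangle\langle v\rvert$. On the right we get a positive multiple of the diagonal projection onto the span of the $\ket a$ with $a\in\calE'$. Every basis vector in this span must therefore occur in $v$, that is, $\calE'\subset\calE$. Thus $\calE'=\calE$ and $\dim\calE=\calD$, which gives \eqref{eq:dom}.
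\end{proof}

Let $\calS(Y)\subset V(\partial Y)$ be the span of the $\calE$-coloured networks in a handlebody $Y$. It is the part of \eqref{eq:handlebody} in which all $a_i$ belong to $\calE$. Since $\calE'=\calE$, the projection onto it is
\[
Q_Y=\prod_{i=1}^gW_{\mu_i}(\Omega_\calE).
\]

\begin{lemma}\label{lem:support}
For every handlebody, $\calB(Y)=\calS(Y)$. Consequently, every $\calE$-coloured network in $\Sigma\times[0,1]$ acts diagonally on $V(\Sigma)$.
\end{lemma}
\begin{proof}
The projection $Q_Y$ is diagonal and fixes $v_Y$, so $\calB(Y)\subset\calS(Y)$. By \eqref{eq:dom} and Lemma~\ref{lem:diag},
\[
\lvert v_Y\rangle\langle v_Y\rvert=\prod_{i=1}^gW_{\mu_i}(\Omega_\calC)\ge\calD^{-g}Q_Y .
\]
So every basis vector in the range of $Q_Y$ occurs in $v_Y$. The last claim follows from Lemma~\ref{lem:diag}, because any network lies in an embedded handlebody.
\end{proof}

\subsection{Invariants of three-manifolds}
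The category $\calE$ is symmetric. By Deligne's theorem~\cite{Deligne} it is $\Rep(G,z)$, the representations of a finite group $G$ graded by a central element $z$ with $z^2=1$. Here $|G|=\dim\calE=\calD$.

In a connected spin three-manifold $X$, an $\calE$-coloured network $N$ defines a conjugation invariant function $f_N$ on $\Hom(\pi_1X,G)$. For $z=1$ this is the usual Wilson network: one contracts the vertex tensors along the edges using the holonomy. In general, the spin structure identifies the fundamental group of the frame bundle with $\pi_1X\times\ZZ_2$. We send the full rotation to $z$, view the ribbons as paths in the frame bundle, and contract in super vector spaces. The spin structure only fixes the signs of the odd strands, as in~\cite{Barrett}.

The function $f_N$ respects the skein relations of $\calE$. It is multiplicative under disjoint unions of networks, and natural under embeddings that preserve the spin structure. For a handlebody $Y$, the Peter--Weyl theorem applied to \eqref{eq:handlebody} shows that $N\mapsto f_N$ identifies $\calS(Y)$ with the space of all invariant functions on $\Hom(\pi_1Y,G)=G^g$. The coefficient of the empty network is the average of the function.

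\begin{prop}\label{prop:count}
For every closed connected oriented three-manifold $M$,
\[
|V(M)|=|\Hom(\pi_1M,G)|\,/\,|G| .
\]
If $\calC$ has central charge zero, then $V(M)>0$.
\end{prop}
\begin{proof}
Choose a spin structure on $M$ and a Heegaard splitting of genus $g\ge3$, with handlebodies $Y,Y'$ and surface $\Sigma$. Then
\begin{equation}\label{eq:heegaard}
V(M)=\calD^{g-1}\langle v_{Y'},v_Y\rangle ,
\end{equation}
up to a phase if the central charge is not zero. We fix the basis of $V(\Sigma)$ so that $v_Y\ge0$.

Let $F$ be $\Sigma$ minus an open disk that avoids the chosen meridians of $Y$ and $Y'$. Let $\mathcal M$ be the set of conjugacy classes in $\Hom(\pi_1F,G)$, and write $|\sigma|$ for the size of a class $\sigma$. The classes that factor through $\pi_1Y$ form a subset $\mathcal M_Y$, and $\mathcal M_{Y'}$ is defined in the same way.

The manifold $F\times[0,1]$ is a handlebody, and stacking networks in it corresponds to multiplying functions. So $W$ is a unital representation on $V(\Sigma)$ of the algebra of functions on $\mathcal M$. By Lemma~\ref{lem:support} it is diagonal. Each basis vector $b$ therefore has a class $\sigma(b)\in\mathcal M$ with $W(f)b=f(\sigma(b))b$. Pushing a network into $Y$ restricts its function to $\mathcal M_Y$. Hence
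\begin{equation}\label{eq:weights}
\sum_b|v_Y(b)|^2f(\sigma(b))=\langle v_Y,W(f)v_Y\rangle=|G|^{-g}\sum_{\sigma\in\mathcal M_Y}|\sigma|\,f(\sigma).
\end{equation}
In particular $\sigma$ maps $\supp v_Y$ onto $\mathcal M_Y$. By Lemma~\ref{lem:support} both sets have $\dim\calS(Y)$ elements, so this map is a bijection. Then \eqref{eq:weights} gives
\begin{equation}\label{eq:amp}
|v_Y(b)|^2=|G|^{-g}\,|\sigma(b)|,\qquad b\in\supp v_Y .
\end{equation}

Conversely, suppose that $\sigma(b)\in\mathcal M_Y$. We have $Q_Y=W(f)$ for some $f$, and $Q_Yv_Y=v_Y$ shows that $f=1$ on $\mathcal M_Y$. So $Q_Yb=b$, and $b\in\supp v_Y$ by Lemma~\ref{lem:support}. The same statements hold for $Y'$. It follows that $\sigma$ is a bijection from $\supp v_Y\cap\supp v_{Y'}$ onto $\mathcal M_Y\cap\mathcal M_{Y'}$. By van Kampen's theorem, this is the set of conjugacy classes in $\Hom(\pi_1M,G)$.

The vector $v_{Y'}$ is non-negative up to a phase, so there is no cancellation in \eqref{eq:heegaard}. With \eqref{eq:amp} we obtain
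\[
|V(M)|=|G|^{g-1}\sum_{\sigma\in\mathcal M_Y\cap\mathcal M_{Y'}}|G|^{-g}|\sigma|=\frac{|\Hom(\pi_1M,G)|}{|G|}.
\]

Finally, let the central charge be zero. The mapping class group of $\Sigma$ then acts linearly on $V(\Sigma)$, by permutation matrices times phases. These phases form a character. The group is perfect for $g\ge3$~\cite[Thm.~5.2]{FM}, so the character is trivial. As $v_{Y'}$ is the image of $v_Y$ under a mapping class, $v_{Y'}\ge0$, and so $V(M)>0$.
\end{proof}

\begin{proof}[Proof of the direct part of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:nonneg}, $V$ is non-negative. The invariant of a connected $M$ for $\Rep D(G)$ is $|\Hom(\pi_1M,G)|/|G|$, see~\cite{DW,TV}. If $\calC$ has central charge zero, Proposition~\ref{prop:count} shows that $\calC$ and $\Rep D(G)$ have the same invariants. They are then equivalent by Proposition~\ref{prop:rigid}.

In general, $\calC\boxtimes\calC^{\rm rev}$ has central charge zero. Its invariant is $|V(M)|^2$, which is that of $\Rep D(G\times G)$, and Proposition~\ref{prop:rigid} applies again.
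\end{proof}

\section{Application: Levin--Wen phases}\label{sec:LW}
It remains to prove Theorem~\ref{thm:stab} and the converse part of Theorem~\ref{thm:main}.

\subsection{Stability along gapped paths}
Adding spins in a fixed product state does not affect Definition~\ref{def:real}. Given a gapped path, let $U_\Gamma$ be its spectral flow (Appendix~\ref{app:flow}) and put $\tilde J_\Gamma=U_\Gamma J_\Gamma$. The flow maps the initial low-energy space onto the final one. It commutes with isomorphisms of coverings and is multiplicative under disjoint unions. This gives (R0).

For a modification, take $O$ from (R1) with $u/2$ in place of $u$. Then
\[
\|(U_{\Gamma'}OU_\Gamma^*)\tilde J_\Gamma-\tilde J_{\Gamma'}T\|\le\eta(u).
\]
By Lemma~\ref{lem:flow}, $U_{\Gamma'}OU_\Gamma^*$ is within $\eta(u)$ of a contraction supported in $B_{r+u}(x)$. This proves (R1).

For (R2), let $O$ be supported in $B_{w-u}(x)$. We may assume that $u\le w/2$, so that this ball contains $B_r(x)$. We have $\tilde J_{\Gamma'}^*O\tilde J_\Gamma=J_{\Gamma'}^*(U_{\Gamma'}^*OU_\Gamma)J_\Gamma$. By Lemma~\ref{lem:flow}, the operator in parentheses is within $\eta(u)\|O\|$ of one supported in $B_{w-u/2}(x)$. Now (R2) for the initial family applies. This proves the first part of Theorem~\ref{thm:stab}.

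\subsection{The Levin--Wen models}
The Levin--Wen model of $\calF$ is defined on any cell decomposition of an oriented surface. We use the version with spins on the vertices~\cite{GHK}. We enlarge the vertex spaces to a common dimension and penalize the added states. The Hamiltonian is a sum of commuting projections. Its ground space is the string-net space of the surface, which is naturally isometric to $V(\Sigma)$ for $\calC=\calZ(\calF)$~\cite{Kirillov,TV}. This gives (R0).

We also use the standard description of the local ground spaces~\cite{Kirillov,GHK,JNPW}. Let $X$ be a subsurface that is a union of faces. The vectors on $X$ that satisfy all constraints inside $X$ form the string-net space of $X$ with marked boundary. Each boundary circle carries an action of the tube algebra, by operators supported next to that circle. The terms of the Hamiltonian that straddle the circle act on this space through the tube algebra. The irreducible modules $M_a$ of the tube algebra are indexed by the simple objects of $\calZ(\calF)$. The space of a disk is $M_1$, and that of an annulus is $\bigoplus_aM_a\otimes M_{\bar a}$. The inclusion of the summand $a=1$ induces the $1$-handle map.

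Given a modification, take a disk in $S_L$ that contains $B_r(x)$ and is contained in $B_w(x)$. Its preimage in $\Gamma$ is a union of disks. Its preimage in $\Gamma'$ has the same boundary and is a union of disks, except that in case (M2) two of them are replaced by an annulus. By Schur's lemma, the intertwiners of the tube algebras from the first local ground space to the second are the multiples of a single isometry. This isometry induces $T$ on the global ground spaces.

Taking the disk as small as possible gives (R1). Taking it as large as possible gives (R2), because the compression of an operator supported away from the boundary is an intertwiner. In both cases the error is zero once $u$ exceeds a constant. This completes the proof of Theorem~\ref{thm:stab}.

For $\calF=\mathrm{Vec}_G$ the model is Kitaev's quantum double model. The vertex spaces have bases of tuples of group elements with product one. The edge projections are diagonal, and each face projection is an average of partial permutation matrices. So the family is stoquastic, which proves the converse part of Theorem~\ref{thm:main}.

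\section{Concluding remarks}
Quantum double models were the test case for the stability of charges in~\cite{CNN}. Theorem~\ref{thm:main} shows that their anyon theories are singled out by an elementary property of the Hamiltonian. We end by stating what the theorem does not cover.

First, the Hamiltonian has to be given at branch faces, where it must be stoquastic and gapped and must not bind an anyon. We have not shown that every stoquastic interaction on the flat lattice $\ZZ^2$ admits such an extension.

Second, for non-zero central charge we obtain only part 1 of the theorem. A stoquastic Hamiltonian is real, and so invariant under time reversal. One therefore expects its central charge to vanish, but we have not derived this from Definition~\ref{def:real}.

Third, there are weaker ways of avoiding a sign problem. Shackleton~\cite{Shackleton} has found sign-free series expansions for twisted quantum doubles, using Hamiltonians that are not stoquastic. It would be interesting to know whether twisted doubles are the only anyon theories in that larger class.

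\appendix
\section{Spectral flow on branched coverings}\label{app:flow}
We regard the sites above one vertex of $S_L$ as a single spin. All Hamiltonians then have finite range on $S_L$, whose balls satisfy $|B_r(x)|\le C(1+r)^2$ uniformly in $L$. For a gapped path $H_\Gamma(s)$, the spectral flow of~\cite{BMNS} is $U_\Gamma=U_\Gamma(1)$, where
\[
\partial_sU_\Gamma(s)=iD_\Gamma(s)U_\Gamma(s),\qquad
D_\Gamma(s)=\sum_v\int dt\,W_\gamma(t)\,e^{itH_\Gamma(s)}\,\partial_sh_{\Gamma,v}(s)\,e^{-itH_\Gamma(s)},
\]
and $U_\Gamma(0)=1$. The function $W_\gamma$ depends only on the gap and decays like $e^{-c|t|/\ln^2|t|}$. By~\cite{BMNS}, the flow transports the low-energy spectral projections and obeys a Lieb--Robinson bound with tails $e^{-cu/\ln^2u}$; see also~\cite[App.~B]{CNN}. Thus conjugation by $U_\Gamma(s)$ or its inverse enlarges supports by at most $u$, up to a relative error $\eta(u)$.

\begin{lemma}\label{lem:flow}
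Let $\Gamma$ and $\Gamma'$ coincide outside $B_r(x)$, and let $O$ be a contraction supported in $B_r(x)$. Then $U_{\Gamma'}^*OU_\Gamma$ and $U_{\Gamma'}OU_\Gamma^*$ are within $\eta(u)$ of contractions supported in $B_{r+u}(x)$.
\end{lemma}
\begin{proof}
The two Hamiltonians have the same terms outside $B_{r+2R}(x)$. By Duhamel's formula and the Lieb--Robinson bound, the terms of $D_{\Gamma'}$ and $D_\Gamma$ at distance more than $u/2$ from this ball differ by at most $\eta(u)$. Each remaining term is within $\eta(u)$ of an operator supported in $B_{r+u}(x)$. Hence so is $D_{\Gamma'}-D_\Gamma$.

The unitary $X=U_\Gamma^*U_{\Gamma'}$ solves $\partial_sX=iU_\Gamma^*(D_{\Gamma'}-D_\Gamma)U_\Gamma X$. It is therefore within $\eta(u)$ of a unitary supported in $B_{r+2u}(x)$. Now write
\[
U_{\Gamma'}^*OU_\Gamma=X^*(U_\Gamma^*OU_\Gamma),\qquad U_{\Gamma'}OU_\Gamma^*=U_\Gamma(XO)U_\Gamma^*,
\]
and rescale $u$. The approximants can be taken to be normalized partial traces, which are contractions.
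\end{proof}

\section{Equivalence of modular tensor categories}\label{app:rigid}
It has long been expected that partition functions determine a topological order, see for example~\cite{KongWen}. We include a proof of the form that we need. It follows the method of invariant theory used for semisimple Hopf algebras by Datt, Kodiyalam and Sunder~\cite{DKS} and by Meir~\cite{Meir}.

\begin{prop}\label{prop:rigid}
Let $\calC_1,\calC_2$ be unitary modular tensor categories of central charge zero. If $V_1(M)=V_2(M)$ for all closed connected oriented three-manifolds $M$, then $\calC_1$ and $\calC_2$ are braided tensor equivalent.
\end{prop}
\begin{proof}
Taking $M=S^3$ shows that the two categories have the same $\calD$.

\emph{Reduction to contractions.} For either category consider the Hilbert space
\[
\mathcal U=\bigoplus_{a,b,c}\Hom(c,a\otimes b),\qquad\alpha^*\alpha'=\langle\alpha,\alpha'\rangle1_c .
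\]
The braiding defines an operator $\mathsf R$ on $\mathcal U$. The associators, extended by zero, define an operator $\mathsf F$ on $\mathcal U\otimes\mathcal U$. For $i=1,2,3$, let $p^i_a$ be the projection onto the summands whose $i$-th label is $a$, and put $\Delta_{ij}=\sum_ap^i_a\otimes p^j_a$.

Suppose that a unitary $\mathcal U_1\to\mathcal U_2$ intertwines all these operators. The $p^i_a$ are the minimal projections of the algebra spanned by the slices of $\Delta_{ii}$. So the unitary induces three bijections between the sets of simple objects, and the $\Delta_{ij}$ force them to agree. It is therefore a family of unitaries between the fusion spaces that preserves associators and braidings. Such a family is a braided tensor equivalence.

The polynomial invariants of a compact group separate its orbits. By the first fundamental theorem of invariant theory, the invariants of the unitary group are spanned by complete contractions. It thus suffices to show that every complete contraction of copies of $\mathsf R$, $\mathsf F$, $\Delta_{ij}$, their adjoints and the identity has the same value for both categories. This includes the dimension of $\mathcal U$.

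\emph{Contractions are sums over coloured links.} A matrix element of the identity or of $\mathsf R$ is the value of a theta network in $S^3$, twisted in the second case, divided by a quantum dimension. A matrix element of $\mathsf F$ is the value of a tetrahedral network, divided by a quantum dimension. A factor $\Delta_{ij}$ consists of two identities together with the constraint that two colours agree. So a contraction is a sum over colourings of networks in a disjoint union of three-spheres. The vertices come in pairs, labelled by $\alpha$ and $\alpha^*$, and $\alpha$ is summed over an orthonormal basis.

Remove small balls around two paired vertices and glue the boundary spheres. By the gluing axiom~\cite{Turaev}, the invariant of the resulting manifold and network is $\calD d_c^{-1}$ times the sum over $\alpha$. After doing this for all pairs, we have a framed oriented link $K$ in a closed manifold $X$, neither of which depends on the category. The contraction equals
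\begin{equation}\label{eq:contr}
\calD^{\,j}\sum_{a_1,\dots,a_q}d_{a_1}^{k_1}\cdots d_{a_q}^{k_q}\;V(X,K;a_1,\dots,a_q).
\end{equation}
Here the components of $K$ are divided into $q$ classes, and all components in class $i$ have colour $a_i$. The integers $j$ and $k_i$ are again independent of the category.

\emph{Removing the link.} Let $\Sigma_{h,m}$ be the surface of genus $h$ with $m$ boundary circles. The Verlinde formula states that
\[
V(S^1\times\Sigma_{h,m})=\sum_a(d_a/\calD)^{2-2h-m}\,\ket a^{\otimes m},
\]
where $\ket a$ refers to the solid torus whose meridian is the factor $S^1$. Consider a class with $m$ components and exponent $k$. Replacing the tubular neighbourhoods of its components by $S^1\times\Sigma_{h,m}$ performs the sum over its colour with weight $(d_a/\calD)^{2-2h-m}$.

By Lagrange interpolation there is a polynomial $p$ with $x^k=x^{2-m}p(x^{-2})$ for all of the finitely many quantum dimensions $x$ of $\calC_1$ and $\calC_2$. So the weight $d_a^k$ is a linear combination of the weights just obtained. Doing this for every class expresses \eqref{eq:contr} as a linear combination of invariants of closed three-manifolds. The manifolds and the coefficients are the same for both categories, so the two values agree.
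\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Commun. Math. Phys.} 309 (2012).
\bibitem{BJQ} M.~Barkeshli, C.-M.~Jian, X.-L.~Qi. Twist defects and projective non-Abelian braiding statistics. \emph{Phys. Rev. B} 87 (2013).
\bibitem{Barrett} J.~W.~Barrett. Skein spaces and spin structures. \emph{Math. Proc. Cambridge Philos. Soc.} 126 (1999).
\bibitem{BE} I.~Berstein, A.~L.~Edmonds. On the construction of branched coverings of low-dimensional manifolds. \emph{Trans. Amer. Math. Soc.} 247 (1979).
\bibitem{BolsKjaer} A.~Bols, B.~Kj{\ae}r. Sector theory of Levin--Wen models II: fusion and braiding. arXiv:2603.01936.
\bibitem{CNN} M.~Cha, P.~Naaijkens, B.~Nachtergaele. On the stability of charges in infinite quantum spin systems. \emph{Commun. Math. Phys.} 373 (2020); arXiv:1804.03203.
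\bibitem{DKS} S.~Datt, V.~Kodiyalam, V.~S.~Sunder. Complete invariants for complex semisimple Hopf algebras. \emph{Math. Res. Lett.} 10 (2003).
\bibitem{Deligne} P.~Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.} 2 (2002).
\bibitem{DW} R.~Dijkgraaf, E.~Witten. Topological gauge theories and group cohomology. \emph{Commun. Math. Phys.} 129 (1990).
\bibitem{ERW} P.~Etingof, E.~Rowell, S.~Witherspoon. Braid group representations from twisted quantum doubles of finite groups. \emph{Pacific J. Math.} 234 (2008).
\bibitem{FM} B.~Farb, D.~Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.
\bibitem{GSR} O.~Golan, A.~Smith, Z.~Ringel. Intrinsic sign problem in fermionic and bosonic chiral topological matter. \emph{Phys. Rev. Research} 2, 043032 (2020).
\bibitem{GHK} D.~Green, P.~Huston, K.~Kawagoe, D.~Penneys, A.~Poudel, S.~Sanford. Enriched string-nets and their excitations. \emph{Quantum} 8 (2024).
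\bibitem{Hastings} M.~B.~Hastings. How quantum are non-negative wavefunctions? \emph{J. Math. Phys.} 57 (2016).
\bibitem{JNPW} C.~Jones, P.~Naaijkens, D.~Penneys, D.~Wallick. Local topological order and boundary algebras. arXiv:2307.12552.
\bibitem{Kirillov} A.~Kirillov Jr. String-net model of Turaev--Viro invariants. arXiv:1106.6033.
\bibitem{Kitaev} A.~Kitaev. Fault-tolerant quantum computation by anyons. \emph{Ann. Phys.} 303 (2003).
\bibitem{KongWen} L.~Kong, X.-G.~Wen. Braided fusion categories, gravitational anomalies, and the mathematical framework for topological orders in any dimensions. arXiv:1405.5858.
\bibitem{LevinWen} M.~A.~Levin, X.-G.~Wen. String-net condensation: a physical mechanism for topological phases. \emph{Phys. Rev. B} 71 (2005).
\bibitem{Meir} E.~Meir. Semisimple Hopf algebras via geometric invariant theory. \emph{Adv. Math.} 311 (2017).
\bibitem{Mueger} M.~M\"uger. On the structure of modular categories. \emph{Proc. London Math. Soc.} 87 (2003).
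\bibitem{Ogata} Y.~Ogata. A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality. \emph{J. Math. Phys.} 63 (2022); arXiv:2106.15741.
\bibitem{RK} Z.~Ringel, D.~L.~Kovrizhin. Quantized gravitational responses, the sign problem, and quantum complexity. \emph{Science Advances} 3 (2017).
\bibitem{Seo} D.~Seo, M.~You, H.-C.~Kim, G.~Y.~Cho. Most two-dimensional bosonic topological orders forbid sign-problem-free quantum Monte Carlo simulation: nonpositive Gauss sum as an indicator. Preprint, 2025.
\bibitem{Shackleton} L.~Shackleton. Twisted quantum doubles are sign problem-free. Preprint, 2025.
\bibitem{SGR} A.~Smith, O.~Golan, Z.~Ringel. Intrinsic sign problems in topological quantum field theories. \emph{Phys. Rev. Research} 2, 033515 (2020).
\bibitem{Turaev} V.~G.~Turaev. \emph{Quantum Invariants of Knots and 3-Manifolds}. De Gruyter, 1994.
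\bibitem{TV} V.~Turaev, A.~Virelizier. \emph{Monoidal Categories and Topological Field Theory}. Birkh\"auser, 2017.
\end{thebibliography}
\end{document}
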